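\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\op}{\mathrm{op}}
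\newcommand{\CE}{\mathrm{CE}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Hopf}{Hopf}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\PBW}{PBW}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PSh}{PSh}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\tot}{tot}
\DeclareMathOperator{\und}{und}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Free}{Free}

\title{Dunn Additivity Through Classical Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the rational chains of the Boardman--Vogt tensor product
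$\cO\otimes\E_2$, as a Hopf operad, for every $\infty$-operad $\cO$. The
chains of a unital $\infty$-operad carry a canonical
Poincar\'e--Birkhoff--Witt filtration, and tensoring with $\E_2$ passes to its
shifted associated graded. Equivariantly for rotations of the plane, it is the
Rees construction. It follows that the rational stabilization of operads under
tensoring with $\E_1$ is reached after two steps, and we identify the stable
$\infty$-category. We also describe free $\cO\otimes\E_n$-algebras for
$n\geq2$, and show that $\cO\otimes\E_n$ is formal whenever $\cO$ is a unital
operad in sets with a unital multiplication.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Chu and Haugseng \cite{CH} describe homotopy-coherent algebraic structures by
cartesian patterns, and prove a colimit formula for free algebras when the
pattern is extendable. Patterns make it easy to combine structures: an
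$\cO$-algebra with $n$ further associative multiplications, all compatible with
each other, is an algebra for the product $\cO\times\Delta^{n,\op}$. But such
products need not be extendable (already $\Delta^{2,\op}$ is not), and to
understand them one has to compute the associated $\infty$-operad, the
Boardman--Vogt tensor product $\cO\otimes\E_n$. This is defined by a universal
property that says little about its operations. For $\cO=\E_m$ the answer is the
additivity theorem $\E_m\otimes\E_n\simeq\E_{m+n}$ of Dunn \cite{Dunn} and Lurie
\cite[Theorem 5.1.2.2]{HA}. For general factors there are connectivity estimates
\cite{SY} and results on arity truncations \cite{KK}.

Our goal is to solve this problem rationally for arbitrary $\cO$. We keep track
of the operadic composition together with the diagonals, so that we compute
$C_*(\cO\otimes\E_n)=C_*(\cO\otimes\E_n;\Q)$ as a homotopy-coherent \emph{Hopf
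operad}. For simply connected spaces of finite type this is the full rational
homotopy type of the operad. Since $\E_n\simeq\E_0\otimes\E_n$, we can replace
$\cO$ by its unitalization $\cO\otimes\E_0$ and assume that it is unital.

Let $P$ be a unital Hopf operad, and write $P(K)$ for its operations with inputs
indexed by a finite set $K$. For a partition $\pi$ of $K$, the diagonal and the
insertion of units give a map $P(K)\to\bigotimes_{b\in\pi}P(b)$. Let $\rk\pi$ be
$|K|$ minus the number of blocks of $\pi$, and set
\begin{equation}\label{eq:pbw}
F^wP(K)=\fib\Bigl(P(K)\longrightarrow\lim_{\rk\pi<w}\ \bigotimes_{b\in\pi}P(b)\Bigr).
\end{equation}
For the associative operad this is the usual Poincar\'e--Birkhoff--Witt (PBW)
filtration. Its last term $L_P(K)=F^{|K|-1}P(K)$ is the complex of
\emph{primitive operations}, and its associated graded, the \emph{classical
limit} of $P$, is
\begin{equation}\label{eq:cl}
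\cl(P)(K)_w\simeq\bigoplus_{\rk\pi=w}\ \bigotimes_{b\in\pi}L_P(b).
\end{equation}

\begin{thm}\label{thm:A}
Let $\cO$ be any unital $\infty$-operad, with a chosen set of colours.
\begin{enumerate}[(i)]
\item The filtration \eqref{eq:pbw} canonically makes $C_*\cO$ a filtered Hopf
operad.
\item For even $n\geq2$ there is an equivalence of Hopf operads, natural in
$\cO$,
\[ C_*(\cO\otimes\E_n)\ \simeq\ \bigoplus_{w}\cl(C_*\cO)_w[nw]. \]
For all $n\geq2$ the Hopf operad $C_*(\cO\otimes\E_n)$ depends only on
$\cl(C_*\cO)$, and its own filtration splits naturally.
\item Let $S^1$ act on $\E_2$ by rotations. As a Hopf operad with $S^1$-action,
$C_*(\cO\otimes\E_2)$ is naturally equivalent to the one associated to the Rees
construction
\[ \bigoplus_{w\in\Z}F^wC_*\cO\,[2w] \]
over $C^*(BS^1)=\Q[u]$.
\end{enumerate}
\end{thm}

Tensoring with $\E_1$ plays the role of suspension for operads, so one can ask
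for the corresponding stable homotopy theory. Call a weight-graded Hopf operad
\emph{classical} if its primitive operations of arity $k$ have weight $k-1$.

\begin{thm}\label{thm:B}
The classical limit identifies the stabilization of rational Hopf operads under
tensoring with $\E_1$ with the $\infty$-category of classical Hopf operads.
Moreover, two suspensions suffice:
\begin{enumerate}[(i)]
\item Two Hopf operads become equivalent after tensoring with some $\E_n$ if and
only if they do so after tensoring with $\E_2$, if and only if their classical
limits are equivalent. The same holds for homotopies between maps.
\item A Hopf operad is a double suspension if and only if it is an $n$-fold
suspension for every $n$, if and only if it admits a classical grading.
\end{enumerate}
\end{thm}

These are proved in \S\ref{sec:pbw} and \S\ref{sec:main}. In \S\ref{sec:ex} we
deduce that, rationally and for $n\geq2$,
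\[ \Free_{\cO\otimes\E_n}(X)\simeq\Sym\bigl(\Sigma^{-n}L_{\cO}(\Sigma^nX)\bigr), \]
and that $\cO\otimes\E_n$ is formal for every unital operad $\cO$ in sets that
has a unital multiplication, associative or not.

The proof has three steps.
\begin{enumerate}[(1)]
\item We use Day convolution to extend the tensor product from operads in spaces
to Hopf operads in any presentably symmetric monoidal $\infty$-category
(\S\ref{sec:hopf}). This follows the strategy of \cite{CH} of passing from spaces
to presheaves to general targets.
\item A Drinfeld associator identifies $C_*\E_2$, with its rotation action, with
the Rees construction of a filtration $B$ on $C_*\E_0$ (\S\ref{sec:discs}).
\item We show that tensoring with $B$ produces the filtration \eqref{eq:pbw}
(\S\ref{sec:pbw}). This is the main point. It is a purity statement, which we
prove without any model for the tensor product: the weights are bounded below by
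a loop space argument (\S\ref{sec:prim}) and above by a retract argument for
free algebras (\S\ref{sec:degree}).
\end{enumerate}

When $\cO$ is itself a little discs operad, our results come down to known or
expected statements, and we have borrowed ideas from the work on these.
\begin{itemize}
\item For $\cO=\E_0$ and $\E_1$, Theorem~\ref{thm:A}(ii) is the formality of
$\E_n$ \cite{Tam,Kon,LV,FW}. We use the case of $\E_2$ as input. Equivariant
versions are due to \cite{Sev,GS} for $\E_2$ and \cite{KW,BCH} in general.
\item The idea of transporting weights from $\E_2$ along the additivity theorem
is due to Boavida de Brito and Horel \cite{BH}. Krannich and Kupers
\cite[Theorem G]{KK} used it to show that double stabilization is rationally
null on the orientation-preserving automorphisms of $\E_m$. This is the closest
precursor of Theorem~\ref{thm:B}.
\item For $\cO=\E_m$, Theorem~\ref{thm:A}(ii) is a form of the Poisson additivity
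of Rozenblyum and Safronov \cite{Saf}. Part (iii) is then the principle that
rotation equivariance is quantization; see \cite[\S6]{BBBDN} and \cite{But}.
\item The filtered operad $B$ is the operad $\mathbb{BD}_0$ of \cite{CG,MS}.
Quantizing by forming $\E_m$-algebras in $\mathbb{BD}_0$-algebras is discussed in
\cite[\S4.2]{CC}. Primitive operations of strict Hopf operads were studied by
Livernet and Patras \cite{LP}.
\end{itemize}
We make no integral claims. Indeed, the splitting already fails for $\E_2$ modulo
$2$, since $C_*(\E_2(2);\mathbb{F}_2)\to\mathbb{F}_2$ has no
$\Sigma_2$-equivariant section.

\section{Hopf Operads and Day Convolution}\label{sec:hopf}

In this section we describe unital operads by a finite product theory, and use
this to define Hopf operads and their tensor product.

\begin{notation}
We write $\cS$ for the $\infty$-category of spaces and $\cD$ for the derived
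$\infty$-category of $\Q$, graded homologically. The letter $\cV$ denotes a
presentably symmetric monoidal $\infty$-category. A \emph{base change functor} is
a colimit-preserving symmetric monoidal functor between such $\infty$-categories,
for example $C_*\colon\cS\to\cD$.
\end{notation}

\begin{defn}
For a set $C$, let $\Op_C$ be the $\infty$-category of unital $\infty$-operads
(those with contractible spaces of nullary operations) equipped with an
essentially surjective map from $C$ to their colours. A \emph{profile} is a
non-empty finite set $K$ with input colours $x_i\in C$ for $i\in K$ and an output
colour $y\in C$. We write $\cO(K)$ for the corresponding space of operations.
Non-empty subsets of $K$ are again profiles, with the same output colour.

For a finite list $t$ of profiles, let $\cO_t$ be the free unital $C$-coloured
operad in sets on generators with these profiles. Let $\T_C$ be the opposite of
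the category of the operads $\cO_t$. It has finite products, given by
concatenating lists. We drop $C$ from the notation when it is a point.
\end{defn}

\begin{lemma}
The $\infty$-category $\Op_C$ is equivalent to that of finite-product-preserving
functors $\T_C\to\cS$. In particular, it is freely generated under sifted
colimits by the operads $\cO_t$.
\end{lemma}
\begin{proof}
We use that $\infty$-operads are modelled by simplicial operads
\cite{Bar,CHH,CM}. The functors $\cO\mapsto\cO(K)$ on $\Op_C$ are jointly
conservative and preserve limits and sifted colimits. Hence the finitely
generated free objects are compact projective generators
\cite[Corollary 4.7.3.18]{HA}. It remains to identify the free object $\cO'_t$ on
$t$ with $\cO_t$. By \cite{Moe}, every unital $\infty$-operad is equivalent to a
simplicial operad whose spaces of nullary operations are single points. There is
therefore a map $\cO_t\to\cO'_t$ that preserves the generators. So $\cO'_t$ is a
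retract of $\cO_t$. It is then discrete, and has the universal property of
$\cO_t$.
\end{proof}

Lurie's tensor product \cite[\S\S2.2.5, 3.2.4]{HA} preserves colimits in each
variable, is associative and commutative up to natural equivalence, and satisfies
\[ \Alg_{\cO\otimes\cQ}(\cV)\simeq\Alg_{\cO}(\Alg_{\cQ}(\cV)), \]
where algebras are tensored pointwise. The functor $-\otimes\E_0$ is the
localization onto unital $\infty$-operads \cite[\S2.3.1]{HA}. Sifted colimits in
$\Op_C$ are thus computed in $\infty$-operads, and we get a functor
$\otimes\colon\Op_C\times\Op_{C'}\to\Op_{C\times C'}$ that preserves sifted
colimits in each variable.

\begin{defn}
A \emph{Hopf operad} in $\cV$ is a symmetric monoidal functor
$P\colon(\T_C,\times)\to(\cV,\otimes)$. We write $\Hopf_C(\cV)$ for the
$\infty$-category of these.
\end{defn}

The diagonals in $\T_C$ make each $P(K)$ a cocommutative coalgebra, so this is
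the coherent version of a unital operad in cocommutative coalgebras. We have
$\Hopf_C(\cS)=\Op_C$, and we regard $\cO\in\Op_C$ as a Hopf operad in any $\cV$
through the unit $\cS\to\cV$.

On the presheaf $\infty$-category $\PSh(\T_C)$, Day convolution is the cartesian
product. By its universal property (\cite[\S6]{CH}, \cite[\S4.8.1]{HA}), a Hopf
operad $P$ is the same thing as a base change functor
$P_!\colon\PSh(\T_C)\to\cV$. Likewise, a pair $(P,Q)$ of Hopf operads gives a
base change functor $(P,Q)_!\colon\PSh(\T_C\times\T_{C'})\to\cV$ extending
$(t,t')\mapsto P(t)\otimes Q(t')$.

\begin{defn}
Let $W$ be the $(C\times C')$-coloured Hopf operad in $\PSh(\T_C\times\T_{C'})$
given by $(t,t')\mapsto\cO_t\otimes\cO_{t'}$. For $P\in\Hopf_C(\cV)$ and
$Q\in\Hopf_{C'}(\cV)$ we define
\[ P\boxtimes Q=(P,Q)_!\circ W. \]
\end{defn}

\begin{propn}\label{propn:box}\
\begin{enumerate}[(i)]
\item The product $\boxtimes$ commutes with base change functors, and is computed
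pointwise in diagram $\infty$-categories $\Fun(I,\cV)$ with the pointwise tensor
product.
\item For $\cV=\cS$ it is the tensor product of $\infty$-operads.
\item Up to natural equivalence it is associative and commutative, with unit
$\E_0$.
\item Naturally in $s\in\T_{C\times C'}$ we have
\[ (P\boxtimes Q)(s)\simeq\int^{t\in\T_C}P(t)\otimes(\cO_t\boxtimes Q)(s). \]
\end{enumerate}
\end{propn}
\begin{proof}
For a base change functor $f$ we have $(fP,fQ)_!\simeq f\circ(P,Q)_!$, naturally
in $f$. This gives (i), where for the second claim we let $f$ range over the
evaluation functors. By the coend formula for left Kan extensions,
\[ (P\boxtimes Q)(s)\simeq\int^{t,t'}(\cO_t\otimes\cO_{t'})(s)\otimes P(t)\otimes Q(t'). \]
This implies (iv). For $\cV=\cS$ it also shows that $\boxtimes$ preserves sifted
colimits in each variable and agrees with $\otimes$ on the pairs
$(\cO_t,\cO_{t'})$, which proves (ii). Finally, a tuple of Hopf operads is
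functorially a base change of the universal tuple in presheaves on a product of
categories $\T_C$. By (i) and (ii), $\boxtimes$ is there given pointwise by
$\otimes$, so (iii) follows from the same properties of $\otimes$.
\end{proof}

\section{Primitive Operations}\label{sec:prim}

In this section we define the primitive operations of a Hopf operad, and show
that those of $\cO\otimes\E_n$ become highly connected at a definite rate as $n$
grows.

\begin{defn}
Let $\cV$ be stable, $P\in\Hopf_C(\cV)$, and $K$ a profile. Let $\Pi_K$ be the
poset of partitions of $K$, where $\sigma\leq\pi$ if $\sigma$ refines $\pi$, and
let $\hat1$ be its maximum. A partition is a list of profiles, and diagonals and
insertion of units define a functor $\Pi_K^{\op}\to\T_C$. So we have a diagram
$\pi\mapsto P(\pi)\simeq\bigotimes_{b\in\pi}P(b)$. We set
\[ L_P(\pi)=\fib\Bigl(P(\pi)\to\lim_{\sigma<\pi}P(\sigma)\Bigr),\qquad
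   L_P(K)=L_P(\hat1). \]
For $\cO\in\Op_C$ we abbreviate $L_{C_*\cO}$ to $L_\cO$.
\end{defn}

These limits are finite, so $L$ commutes with base change between stable
$\infty$-categories.

\begin{lemma}\label{lem:layers}
We have $L_P(\pi)\simeq\bigotimes_{b\in\pi}L_P(b)$. If $U\subseteq\Pi_K$ is
downward closed and $U'$ is obtained by removing a set of maximal elements from
$U$, then there is a fibre sequence
\[ \bigoplus_{\pi\in U\setminus U'}L_P(\pi)\to\lim_{\sigma\in U}P(\sigma)\to
   \lim_{\sigma\in U'}P(\sigma). \]
In particular, $P(K)$ is an iterated extension of the objects $L_P(\pi)$.
\end{lemma}
\begin{proof}
The partitions below $\pi$ form the poset $\prod_{b\in\pi}\Pi_b$, on which our
diagram is an external tensor product. The first claim follows because the total
fibre can be formed one variable at a time. For the second, the nerve of $U$ is
obtained from that of $U'$ by attaching, for each removed $\pi$, a cone on
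$\{\sigma<\pi\}$.
\end{proof}

\begin{defn}
An operad $\cR\in\Op_C$ \emph{has a unital multiplication} if for every colour $y$
there is a binary operation $(y,y)\to y$ whose two restrictions to unary
operations are homotopic to the identity. For any $\cR$ we put
\[ \Prim_\cR(K)=\ker\Bigl(H_*\cR(K)\to\prod_{K=I\sqcup J}H_*\cR(I)\otimes H_*\cR(J)\Bigr), \]
where $I$ and $J$ are non-empty.
\end{defn}

For example, $\cO\otimes\E_n$ has a unital multiplication if $n\geq1$.

\begin{lemma}\label{lem:prim}
If $\cR$ has a unital multiplication, then $H_*L_\cR(K)\to H_*\cR(K)$ is injective
with image $\Prim_\cR(K)$.
\end{lemma}
\begin{proof}
By induction on $|K|$ and Lemma~\ref{lem:layers}, the map
$H_*L_\cR(\pi)\to H_*\cR(\pi)$ is injective for $\pi\neq\hat1$. For a downward
closed set $U$ not containing $\hat1$, put $M_U=\lim_{\sigma\in U}C_*\cR(\sigma)$.
We claim that in
\[ H_*\cR(K)\longrightarrow H_*M_U\longrightarrow\prod_{\sigma\in U}H_*\cR(\sigma) \]
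the first map is surjective and the second is injective. The lemma follows by
taking $U=\Pi_K\setminus\{\hat1\}$, since every such partition refines one with
two blocks.

We induct on $|U|$. Choose a maximal $\pi\in U$, put $U'=U\setminus\{\pi\}$, and
consider the fibre sequence $L_\cR(\pi)\to M_U\to M_{U'}$. A class in $H_*M_U$
whose components all vanish maps to zero in $H_*M_{U'}$. It therefore comes from
$H_*L_\cR(\pi)$, and is zero because its component at $\pi$ is.

For surjectivity it suffices to hit the image of each $z\in H_*L_\cR(\pi)$. This
image has component $z$ at $\pi$ and $0$ on $U'$. Multiplying the blocks of $\pi$
in some order gives a map $m\colon\cR(\pi)\to\cR(K)$. Its composite with
$\cR(K)\to\cR(\sigma)$ factors up to homotopy through the restriction to
$\cR(\pi\wedge\sigma)$, and for $\sigma=\pi$ it is homotopic to the identity. For
$\sigma\in U'$ we have $\pi\wedge\sigma<\pi$, so this restriction kills $z$. Thus
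$m_*z$ has the required components, which is enough by injectivity.
\end{proof}

\begin{propn}\label{propn:conn}
For $\cO\in\Op_C$ and $n\geq1$ there is an isomorphism
\[ H_*L_{\cO\otimes\E_{n+1}}(K)\cong
   H_*L_{\cO\otimes\E_n}(K)\otimes\Q[1]^{\otimes K}[-1], \]
compatible with isomorphisms of profiles. In particular, $L_{\cO\otimes\E_n}(K)$
is $(n-1)(|K|-1)$-connective.
\end{propn}
\begin{proof}
For $\cR\in\Op_C$, let $F_\cR$ be the left adjoint of the forgetful functor from
$\Alg_\cR(\cS)$ to $C$-indexed families of pointed spaces. By the formula for
operadic left Kan extensions \cite{HA,CH}, the space $F_\cR(X)_y$ is the coend of
$\cR(J)\times\prod_{j\in J}X_{x_j}$ over finite $C$-labelled sets $J$ and
injections. As in \cite{May}, it is naturally filtered by $|J|$, starting from a
point, with $r$th quotient
\[ \Bigl(\bigvee_{z\in C^r}\cR(z_1,\dots,z_r;y)_+\wedge X_{z_1}\wedge\dots\wedge
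   X_{z_r}\Bigr)_{h\Sigma_r}. \]
In particular it is connected if all the $X_c$ are.

Fix the profile $K$, with colours $x_i$ and $y$, and an integer $N\geq1$. Let
$X^N_c$ be a wedge of spheres $S^N$, one for each $i\in K$ with $x_i=c$. Let
$\psi_i$ be the self-map of $X^N$ of degree $2$ on the $i$th sphere. We say that a
class has \emph{multidegree} $d\in\N^K$ if each $\psi_i$ multiplies it by
$2^{d_i}$. The homology of the $r$th quotient is a sum of pieces of multidegrees
$d$ with $\sum d_i=r$. Hence the filtration splits in homology, and
$H_*F_\cR(X^N)_y$ is an $\N^K$-graded coalgebra.

The piece whose multidegree is the indicator function of $J\subseteq K$ is
$H_*\cR(J)\otimes\Q[N]^{\otimes J}$, embedded by the action map
$\cR(J)\times(S^N)^J\to F_\cR(X^N)_y$. Putting the base point in a coordinate
amounts to restricting the operation. So for $K=I\sqcup J$, the $(I,J)$-component
of the coproduct is induced by $\cR(K)\to\cR(I)\times\cR(J)$. The primitive
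elements of multidegree $(1,\dots,1)$ are therefore
$\Prim_\cR(K)\otimes\Q[N]^{\otimes K}$.

Now let $\cR=\cO\otimes\E_n$. Then $F_\cR(X^N)_y$ is a connected associative
$H$-space, so its rational homotopy is the space of primitives in its homology
\cite[Appendix]{MM}. By Lemma~\ref{lem:prim},
\begin{equation}\label{eq:pi}
\bigl(\pi_*F_\cR(X^N)_y\otimes\Q\bigr)_{(1,\dots,1)}\cong
H_*L_\cR(K)\otimes\Q[N]^{\otimes K},
\end{equation}
and similarly for $\cR\otimes\E_1$.

The classifying space functor from associative monoids to pointed spaces and its
right adjoint $\Omega$ both preserve finite products. They thus induce an
adjunction between $\Alg_{\cR\otimes\E_1}(\cS)$ and
$\Alg_\cR(\cS_*)\simeq\Alg_\cR(\cS)$. Comparing right adjoints, we see that the
classifying space of $F_{\cR\otimes\E_1}(X)$ is $F_\cR(\Sigma X)$. Connected
monoids are grouplike, so
\[ F_{\cR\otimes\E_1}(X^N)\simeq\Omega F_\cR(X^{N+1}), \]
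compatibly with the $\psi_i$ and with isomorphisms of profiles. Applying
\eqref{eq:pi} to both sides gives the isomorphism. The connectivity bound follows
by induction, as $L_{\cO\otimes\E_1}(K)$ is connective by Lemma~\ref{lem:prim}.
\end{proof}

\section{A Degree Bound for Tensor Products}\label{sec:degree}

In this section we bound how much of an operad $\cQ$ can be involved in the
operations of $\cO\otimes\cQ$ of a given arity.

\begin{defn}
We view $\cX=\PSh(\T)$ as the $\infty$-category of space-valued functors of a
finitely generated free one-coloured unital operad $\cQ$. The representable
presheaves are the functors $\cQ\mapsto\cQ(n_1)\times\dots\times\cQ(n_s)$ with
$s\geq0$ and $n_i\geq1$. For $d\geq0$, let $\cX_d\subseteq\cX$ be generated under
colimits by those with $\sum(n_i-1)\leq d$.
\end{defn}

Note that $\cX_d$ is closed under retracts, and that the product of objects of
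$\cX_d$ and $\cX_e$ lies in $\cX_{d+e}$.

\begin{propn}\label{propn:degree}
For every $\cO\in\Op_C$ and every profile $K$, the functor
$\cQ\mapsto(\cO\otimes\cQ)(K)$ lies in $\cX_{|K|-1}$.
\end{propn}
\begin{proof}
Equip $\cG=\Fun(\N^K,\cS)$ with Day convolution, where $\N^K$ is a discrete
monoid. Let $\cA$ be the $\infty$-category of sections of the cartesian fibration
over $\T^{\op}$ classified by $\cQ\mapsto\Alg_\cQ(\cG)$. An object consists of a
$\cQ$-algebra $A_\cQ$ for each $\cQ$, with coherent maps $A_\cQ\to f^*A_{\cQ'}$
for $f\colon\cQ\to\cQ'$. Colimits and tensor products in $\cA$ are computed
separately for each $\cQ$. Since $\Alg_\cO(-)$ commutes with limits and cotensors,
$\Alg_\cO(\cA)$ is the analogous $\infty$-category of sections for
$\cQ\mapsto\Alg_{\cO\otimes\cQ}(\cG)$.

The forgetful functors from these $\infty$-categories have left adjoints, again
computed separately for each $\cQ$ \cite[Proposition 7.3.2.6]{HA}. In particular,
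$\cA$ is monadic over $\Fun(\N^K,\cX)$, with free algebras
\begin{equation}\label{eq:free}
\Free(Y)_d=\coprod_{n\geq0}\Bigl(\cQ(n)\times\coprod_{d_1+\dots+d_n=d}
Y_{d_1}\times\dots\times Y_{d_n}\Bigr)_{h\Sigma_n}.
\end{equation}
This monad preserves sifted colimits, so $\cA$ is presentable.

Write $|d|$ for the sum of the entries of $d$. We call $Y\in\Fun(\N^K,\cX)$
\emph{bounded} if $Y_0=\emptyset$ and $Y_d\in\cX_{|d|-1}$ for $d\neq0$. For
$A\in\cA$, let $\bar A$ be its part in non-zero degrees. Let $\cA'\subseteq\cA$ be
the full subcategory of those $A$ with $A_0\simeq*$ and $\bar A$ bounded. It
contains the unit, which is initial, and is closed under tensor products and
sifted colimits. It contains $\Free(Y)$ for bounded $Y$, by \eqref{eq:free} and
the identity
\[ (n-1)+\sum_{i=1}^n(|d_i|-1)=|d|-1. \]

On algebras with $A_0\simeq*$, the functor $A\mapsto\bar A$ is conservative,
preserves sifted colimits and has left adjoint $\Free$. The associated bar
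resolution writes each $A\in\cA'$ as a geometric realization of free algebras on
bounded objects. As bounded objects are closed under coproducts, it follows that
$\cA'$ is closed under binary coproducts, and hence under all colimits. It also
follows that $\cA'$ is generated under colimits by a set of objects, namely the
free algebras on a generator of $\cX_{|d|-1}$ placed in degree $d$. The symmetric
monoidal inclusion $\cA'\to\cA$ therefore has a lax symmetric monoidal right
adjoint $R$, and this adjunction induces one on $\cO$-algebras.

Let $x_i$ and $y$ be the colours of $K$. Let $Y_c$ consist of one point for each
$i$ with $x_i=c$, placed in the degree given by the $i$th basis vector. Then
$Y_c$ is bounded. Let $A$ be the free $\cO$-algebra in $\cA$ on the family
$(\Free(Y_c))_{c\in C}$. These generators lie in $\cA'$, so their maps to $A$ lift
to $RA$. By freeness the counit $RA\to A$ has a section. Thus $A_y$ is a retract
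of $RA_y$, and lies in $\cA'$.

On the other hand, the value of $A$ at $\cQ$ is the free $\cO\otimes\cQ$-algebra
in $\cG$ on $(Y_c)_{c\in C}$. By the formula for free algebras, applying
operations to the generators identifies $(\cO\otimes\cQ)(K)$ with the part of
$A_y$ in degree $(1,\dots,1)$, naturally in $\cQ$. This lies in $\cX_{|K|-1}$.
\end{proof}

\section{Little Discs as a Filtered Operad}\label{sec:discs}

In this section we put the equivariant formality of $\E_2$ (cf.\ \cite{Sev,GS}) in
the form that we need, with units and diagonals included.

\begin{notation}
For stable $\cV$, let $\Gr(\cV)$ and $\Fil(\cV)$ be the $\infty$-categories of
$\Z$-graded objects and of filtered objects
$\cdots\to F^{w+1}M\to F^wM\to\cdots$, with Day convolution. We call $w$ the
\emph{weight}. For $M\in\cV$, let $M\langle w\rangle$ be the filtered object with
$F^j=M$ for $j\leq w$ and $F^j=0$ for $j>w$. Such objects are \emph{pure of
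weight $w$}; they are closed under colimits and under tensoring with objects of
$\cV$. We use the base change functors
\begin{align*}
\und&\colon\Fil(\cV)\to\cV, & \und M&=\operatorname*{colim}_{w\to-\infty}F^wM,\\
\gr&\colon\Fil(\cV)\to\Gr(\cV), & (\gr M)_w&=F^wM/F^{w+1}M,\\
\tot&\colon\Gr(\cD)\to\cD, & \tot M&=\textstyle\bigoplus_wM_w,\\
\sh^n&\colon\Gr(\cD)\to\Gr(\cD), & (\sh^nM)_w&=M_w[nw]\qquad(n\text{ even}).
\end{align*}
\end{notation}

\begin{defn}
Filtered complexes are the same as graded modules over a polynomial ring on a
generator of weight $-1$ \cite[\S3.1]{Rot}. Applying $\tot\sh^2$, we see that the
\emph{Rees construction} $M\mapsto\bigoplus_wF^wM[2w]$ is a base change functor
from $\Fil(\cD)$ to modules over $\Q[u]=C^*(BS^1)$. We define
\[ \rho\colon\Fil(\cD)\to\Fun(BS^1,\cD) \]
as its composite with the symmetric monoidal left adjoint of the homotopy fixed
point functor. Forgetting the action corresponds to setting $u=0$, so the complex
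underlying $\rho M$ is $\tot\sh^2\gr M$, compatibly with tensor products.
\end{defn}

Recall from \cite{Coh} that for even $n\geq2$ the algebra $H^*\E_n(K)$ is
generated by classes $\omega_{ij}=\omega_{ji}$ of degree $n-1$, pulled back from
arity $2$, subject to the Arnold relations
$\omega_{ij}\omega_{jk}+\omega_{jk}\omega_{ki}+\omega_{ki}\omega_{ij}=0$. The
structure maps of the operad take generators to generators, by a rule that does
not depend on $n$. The odd derivation $\iota$ with $\iota(\omega_{ij})=1$ respects
the relations, squares to zero, and commutes with the structure maps.

\begin{defn}
For $t\in\T$, let $B^\vee(t)$ be the complex with $H^j\E_2(t)$ in homological
degree $j$ and differential $\iota$, filtered by
$F^w=\bigoplus_{j\leq-w}H^j\E_2(t)$. This is a symmetric monoidal functor from
$\T^{\op}$ to dualizable objects of $\Fil(\cD)$. We let $B\in\Hopf(\Fil\cD)$ be
its dual, and put $G=\gr B$.
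\end{defn}

\begin{remark}\label{rmk:B}
The graded Hopf operad $G$ is $H_*\E_2$, with $H_w$ placed in weight $w$ and
degree $-w$. We have $F^wB(K)=0$ for $w\geq|K|$. If $|K|\geq2$, multiplication by
$\omega_{ij}$ contracts the complex underlying $B^\vee(K)$, so
$\und B\simeq C_*\E_0$.
\end{remark}

Let $\ft(K)$ be the Drinfeld--Kohno Lie algebra. It is generated by elements
$t_{ij}=t_{ji}$ of weight $1$, subject to $[t_{ij},t_{kl}]=0$ and
$[t_{ij},t_{ik}+t_{jk}]=0$ for distinct indices. Its centre is spanned by
$c=\sum_{i<j}t_{ij}$. These Lie algebras form a unital operad, that is, a
product-preserving functor $t\mapsto\ft(t)$ on $\T$, and the structure maps
preserve $c$. Write $C^*_{\CE}$ for weight-graded Chevalley--Eilenberg cochains
and $\langle A\rangle=\Map(A,\Q)$ for the Sullivan realization of a commutative
algebra. Then $\widehat\E=\langle C^*_{\CE}\ft\rangle$ is an operad whose spaces
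are the classifying spaces of the groups $\exp\hat\ft(K)$. We use the following
form of the existence of rational associators.

\begin{thm}[{\cite{Dri,Koh,Tam}; see \cite[Chapters I.10 and II.14]{Fre}}]
\label{thm:assoc}
There is a map of unital operads $f\colon\E_2\to\widehat\E$ that is the Malcev
completion on fundamental groups, takes the generator of $\pi_1\E_2(2)$ to
$\exp t_{12}$, and is adjoint to equivalences $C^*_{\CE}\ft(K)\to C^*\E_2(K)$.
Moreover, the algebra map $C^*_{\CE}\ft(K)\to H^*\E_2(K)$ that takes $t_{ij}^\vee$
to $\omega_{ij}$ and kills the other generators is a quasi-isomorphism.
\end{thm}

\begin{propn}\label{propn:rot}
There is an equivalence $\rho B\simeq C_*\E_2$ of Hopf operads in
$\Fun(BS^1,\cD)$.
\end{propn}
\begin{proof}
Since $c$ is central and natural, the formula
\[ A(t)=\bigl(C^*_{\CE}\ft(t)\otimes\Q[u],\ d_{\CE}+u\,\iota_c\bigr), \]
with $\iota_c$ the contraction with $c$, defines a functor from $\T^{\op}$ to
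cofibrant commutative $\Q[u]$-algebras. It preserves finite coproducts. Its
realization is an operad in spaces over $K(\Q,2)$ with fibre $\widehat\E$, and
pulling back along $u\colon BS^1\to K(\Q,2)$ gives an $S^1$-action on
$\widehat\E$. The orbits of this action are the loops $\exp c$, for the
appropriate sign of $u$, since the boundary map of the fibration is dual to the
linear term $u\iota_c$.

We claim that $f$ can be made equivariant. The orbits of the rotation action on
$\E_2(K)$ represent the full twist, which is central in the pure braid group. Its
image in the Malcev completion is central and agrees with $\exp c$ in the
abelianization, so it equals $\exp c$. Let $Z$ be the component of $f$ in
$\Map(\E_2,\widehat\E)$. This is a $1$-type, and a loop in $Z$ is trivial if its
value at one point of each of the connected spaces $\E_2(K)$ is trivial. Hence
the orbit of $f$ under the conjugation action is trivial in $\pi_1Z$. It follows
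that $\pi_1Z\to\pi_1(Z_{hS^1})$ is an isomorphism. So
$Z_{hS^1}\simeq Z\times BS^1$ over $BS^1$, and $f$ lifts to a homotopy fixed
point.

By adjunction we get natural maps of commutative $\Q[u]$-algebras
$A(t)\to C^*(\E_2(t)_{hS^1})$. These correspond to maps of commutative algebras in
$\Fun(BS^1,\cD)$ from the image of $A(t)$ to $C^*\E_2(t)$, which are equivalences
by Theorem~\ref{thm:assoc}.

On the other hand, the projection $A(t)\to(H^*\E_2(t)[u],u\iota)$ is a
quasi-isomorphism, because it is one modulo $u$ and the $u$-adic filtration is
finite in each weight. Its target is the Rees construction of $B^\vee(t)$. Thus
$\rho B^\vee\simeq C^*\E_2$ as functors from $\T^{\op}$ to commutative algebras
that preserve finite coproducts, or equivalently as symmetric monoidal functors.
Now dualize.
\end{proof}

The next result is the formality of $\E_n$ for even $n$. We deduce it from the
case $n=2$, following the idea of \cite{BH}.

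\begin{propn}\label{propn:even}
For even $n\geq2$ we have $\tot\sh^nG\simeq C_*\E_n$ in $\Hopf(\cD)$.
\end{propn}
\begin{proof}
For $n=2$, forget the action in Proposition~\ref{propn:rot}. In general, put
$X=\E_{n-2}\boxtimes\sh^2G$. By Proposition~\ref{propn:box} and additivity,
$\tot X\simeq C_*\E_n$.

Taking the part of weight $0$ is a base change functor on non-negatively graded
complexes. So $X$ is non-negatively graded, with
$X_0\simeq C_*(\E_{n-2}\otimes\E_\infty)\simeq C_*\E_\infty$. By
Proposition~\ref{propn:degree}, $X(2)$ lies in $(\sh^2G)_!(\cX_1)$ and so has
weights at most $1$. Hence $H_{n-1}\E_n(2)$ has weight $1$. As the cohomology is
generated from arity $2$, each $X(t)_w$ is concentrated in degree $(n-1)w$.

Thus $\sh^{-n}X$ takes values in graded complexes whose weight $w$ part lies in
degree $-w$. These form an ordinary symmetric monoidal category, on which homology
is fully faithful. The presentation of $H^*\E_n$ now gives $\sh^{-n}X\simeq G$.
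\end{proof}

\section{Purity and the PBW Filtration}\label{sec:pbw}

In this section we show that tensoring with $B$ equips every Hopf operad with the
filtration \eqref{eq:pbw}, and characterize this filtration. We assume that $\cV$
is \emph{rational}, meaning that it is equipped with a base change functor from
$\cD$. Then $\cV$ is stable, and we can regard $B$ as a Hopf operad in
$\Fil(\cV)$.

\begin{defn}
We call $X\in\Hopf_C(\Fil\cV)$ \emph{pure} if $L_X(K)$ is pure of weight $|K|-1$
for all profiles $K$. For $P\in\Hopf_C(\cV)$ we define
\[ \PBW(P)=P\langle0\rangle\boxtimes B,\qquad
   \cl(P)=\gr\PBW(P)\simeq P\boxtimes G. \]
\end{defn}

By Remark~\ref{rmk:B} we have $\und\PBW(P)\simeq P\boxtimes\E_0\simeq P$.

\begin{thm}\label{thm:pure}
For every $P\in\Hopf_C(\cV)$, the filtered Hopf operad $\PBW(P)$ is pure.
\end{thm}
\begin{proof}
Finite limits commute with colimits in a stable $\infty$-category, so
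Proposition~\ref{propn:box}(iv) gives
\[ L_{\PBW(P)}(K)\simeq\int^{t}P(t)\otimes L_{\cO_t\boxtimes B}(K). \]
It therefore suffices to show that $M=L_{\cO\boxtimes B}(K)\in\Fil(\cD)$ is pure
of weight $k-1$ when $\cO\in\Op_C$ and $k=|K|$.

By Remark~\ref{rmk:B}, the functor $B_!$ takes $\cX_d$ to filtered complexes with
$F^w=0$ for $w>d$. By Proposition~\ref{propn:box}(i),(ii), the object
$(\cO\boxtimes B)(\pi)$ is the image under $B_!$ of
$\cQ\mapsto(\cO\otimes\cQ)(\pi)$. This functor lies in $\cX_{\rk\pi}$ by
Proposition~\ref{propn:degree}. As $\rk\pi\leq k-1$, we conclude that $F^wM=0$ for
$w\geq k$.

Next, Proposition~\ref{propn:even} gives for every even $n\geq2$
\[ \tot\sh^n\gr(\cO\boxtimes B)\simeq C_*\cO\boxtimes C_*\E_n\simeq
   C_*(\cO\otimes\E_n), \]
and so
\[ \bigoplus_w(\gr M)_w[nw]\simeq L_{\cO\otimes\E_n}(K). \]
By Proposition~\ref{propn:conn}, the complex $(\gr M)_w$ is therefore
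$\bigl(n(k-1-w)-(k-1)\bigr)$-connective. It does not depend on $n$, so it vanishes
if $w<k-1$. Thus $F^{w+1}M\to F^wM$ is an equivalence for $w<k-1$, as required.
\end{proof}

\begin{thm}\label{thm:unique}
The functors $\PBW$ and $\und$ are inverse equivalences between $\Hopf_C(\cV)$ and
the full subcategory of pure objects in $\Hopf_C(\Fil\cV)$. The terms of $\PBW(P)$
and $\cl(P)$ are given by \eqref{eq:pbw} and \eqref{eq:cl}.
\end{thm}
\begin{proof}
We must find a natural equivalence $X\simeq\PBW(\und X)$ for pure $X$. Apply the
construction $\PBW$ to $X$ itself, with $\Fil(\cV)$ in place of $\cV$. This gives
a Hopf operad $Y$ in bifiltered objects. Forgetting the new filtration takes $Y$
to $X$, and forgetting the old one takes it to $\PBW(\und X)$.

By Theorem~\ref{thm:pure} for $\Fil(\cV)$ we have
$L_Y(K)\simeq L_X(K)\langle k-1\rangle$, where $k=|K|$. Since $X$ is pure, this
has the form $M\langle k-1\rangle\langle k-1\rangle$ with $M\in\cV$. It thus lies
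in the image of the functor
\[ \delta\colon\Fil(\cV)\to\Fil(\Fil\cV) \]
given by left Kan extension along the diagonal of the poset $\Z^{\op}$. The
diagonal is fully faithful and symmetric monoidal, so $\delta$ is a fully faithful
base change functor. Its image is closed under extensions and tensor products, and
so contains all values of $Y$ by Lemma~\ref{lem:layers}. Hence $Y\simeq\delta Y'$
for a filtered Hopf operad $Y'$, functorially in $X$. Forgetting either filtration
is left inverse to $\delta$, so
\[ X\simeq Y'\simeq\PBW(\und X). \]

Now let $X=\PBW(P)$, and consider the fibre sequence
\[ N\to X(K)\to\lim_{\rk\pi<w}X(\pi). \]
By Lemma~\ref{lem:layers}, $L_X(\pi)$ is pure of weight $\rk\pi$. The third term is
an iterated extension of pure objects of weights less than $w$, so $F^w$ vanishes
on it. The first is an iterated extension of pure objects of weights at least $w$,
so $F^wN\simeq\und N$. This proves \eqref{eq:pbw}, and \eqref{eq:cl} then follows
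from Lemma~\ref{lem:layers}.
\end{proof}

\begin{defn}
Let $\Cl_C\subseteq\Hopf_C(\Gr\cD)$ be the full subcategory of \emph{classical}
Hopf operads, namely those $X$ such that each $L_X(K)$ is concentrated in weight
$|K|-1$.
\end{defn}

\begin{cor}\label{cor:retract}
The functor $\cl$ takes $\Hopf_C(\cD)$ to $\Cl_C$. For $X\in\Cl_C$, the filtration
$\PBW(\tot X)$ is the split filtration associated to the grading of $X$. In
particular $\cl(\tot X)\simeq X$, naturally in $X$.
\end{cor}
\begin{proof}
The first claim follows from Theorem~\ref{thm:pure}. The split filtration is given
by the base change functor $s\colon\Gr(\cD)\to\Fil(\cD)$ with
$sM=\bigoplus_wM_w\langle w\rangle$. It satisfies $\und\circ s\simeq\tot$ and
$\gr\circ s\simeq\mathrm{id}$. If $X$ is classical then $sX$ is pure, so
$sX\simeq\PBW(\tot X)$ by Theorem~\ref{thm:unique}.
\end{proof}

\section{Rational Additivity and Stabilization}\label{sec:main}

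In this section we complete the proofs of the theorems in the introduction.
Theorem~\ref{thm:A}(i) is contained in Theorem~\ref{thm:unique}. Since
$C_*(\cO\otimes\E_n)\simeq C_*\cO\boxtimes\E_n$, equivariantly when $n=2$, the
other two parts are the case $P=C_*\cO$ of the following result.

\begin{thm}\label{thm:main}
There are equivalences of Hopf operads, natural in $P\in\Hopf_C(\cD)$:
\begin{enumerate}[(i)]
\item $P\boxtimes\E_2\simeq\rho\PBW(P)$, equivariantly for $S^1$;
\item $P\boxtimes\E_n\simeq\tot\sh^n\cl(P)$, for even $n\geq2$;
\item $P\boxtimes\E_n\simeq\tot\cl(P\boxtimes\E_n)\simeq
\tot(\cl(P)\boxtimes\E_n)$, for all $n\geq2$.
\end{enumerate}
Moreover, the filtration $\PBW(P\boxtimes\E_n)$ splits naturally for $n\geq2$.
\end{thm}
\begin{proof}
The base change functor $\rho$ takes $P\langle0\rangle$ to $P$ with the trivial
action. By Propositions~\ref{propn:box} and \ref{propn:rot},
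\[ \rho\PBW(P)\simeq P\boxtimes\rho B\simeq P\boxtimes\E_2, \]
which is (i). In the same way, (ii) follows from Proposition~\ref{propn:even}. For
$n\geq2$, part (ii) gives $P\boxtimes\E_n\simeq\tot X$, where
$X=\sh^2\cl(P\boxtimes\E_{n-2})$ is classical. Corollary~\ref{cor:retract} then
provides the splitting and identifies $X$ with $\cl(P\boxtimes\E_n)$. Finally,
\[ \cl(P\boxtimes\E_n)\simeq P\boxtimes\E_n\boxtimes G\simeq\cl(P)\boxtimes\E_n.
\qedhere \]
\end{proof}

The next theorem is the precise form of Theorem~\ref{thm:B}.

\begin{thm}\label{thm:stable}
Let $S$ be the endofunctor $-\boxtimes\E_1$ of $\Hopf_C(\cD)$.
\begin{enumerate}[(i)]
\item There is an equivalence of $\infty$-categories
\[ \operatorname{colim}\bigl(\Hopf_C(\cD)\xrightarrow{S}\Hopf_C(\cD)
   \xrightarrow{S}\cdots\bigr)\simeq\Cl_C, \]
given on the first term by $\cl$. The limit of the tower of iterates of $S$ is
also equivalent to $\Cl_C$.
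\item For Hopf operads $P$ and $P'$, the following are equivalent:
$S^nP\simeq S^nP'$ for some $n$; $\cl(P)\simeq\cl(P')$; and $S^2P\simeq S^2P'$.
The same holds for the relation of homotopy between two maps $P\to P'$.
\item The functors $S^n$ for $n\geq2$ all have the same essential image as
$\tot\colon\Cl_C\to\Hopf_C(\cD)$.
\end{enumerate}
\end{thm}
\begin{proof}
Consider $T=\tot\sh^2\colon\Cl_C\to\Hopf_C(\cD)$. By Theorem~\ref{thm:main} and
Corollary~\ref{cor:retract},
\[ T\circ\cl\simeq S^2,\qquad\cl\circ T\simeq\sh^2. \]
The sequence in which $\cl$ and $T$ alternate thus has the iterates of $S^2$ and
the iterates of $\sh^2$ as cofinal subsequences. As $\sh^2$ is an autoequivalence
of $\Cl_C$, this identifies the colimit, and the limit is treated in the same way.

For (ii), we may increase $n$ to make it even. Then
$\cl\circ S^n\simeq\sh^n\circ\cl$ shows that the first condition implies the
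second, and $S^2\simeq T\circ\cl$ shows that the second implies the third.

For (iii), the image of $S^n$ is contained in that of $\tot$ by
Theorem~\ref{thm:main}(iii). Conversely, for classical $X$ and even $m\geq n$ we
have $\tot X\simeq S^m(\tot\sh^{-m}X)$.
\end{proof}

\begin{remark}
One suspension is not enough. The Hopf operads $C_*\E_0$ and $\tot G$ both have
classical limit $G$. Their suspensions are $C_*\E_1$ and $\tot\cl(C_*\E_1)$, whose
cohomology rings in arity $2$ are $\Q\times\Q$ and $\Q[\epsilon]/(\epsilon^2)$.
This also shows that the suspension $C_*\E_1$ has no classical grading.
\end{remark}

\section{Free Algebras and Formality}\label{sec:ex}

In this section we return to free algebras, and then give a criterion for
$\cO\otimes\E_n$ to be formal.

\begin{lemma}\label{lem:shift}
For $\cO\in\Op_C$ and $n\geq2$ we have
\[ L_{\cO\otimes\E_n}(K)\simeq L_\cO(K)\otimes\Q[n]^{\otimes K}[-n], \]
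compatibly with isomorphisms of profiles.
\end{lemma}
\begin{proof}
For even $n$ this follows from Theorems~\ref{thm:pure} and \ref{thm:main}(ii). For
odd $n$ we then apply Proposition~\ref{propn:conn}, using that a rational complex
with an action of a finite group is determined by its homology.
\end{proof}

\begin{cor}\label{cor:free}
Let $\cV$ be rational, $\cO\in\Op_C$ and $n\geq2$. For a family $X=(X_c)_{c\in C}$
in $\cV$, put
\[ L_\cO(X)_y=\bigoplus_{k\geq1}\Bigl(\bigoplus_{x\in C^k}
   L_\cO(x_1,\dots,x_k;y)\otimes X_{x_1}\otimes\dots\otimes X_{x_k}\Bigr)_{h\Sigma_k}. \]
Then the objects underlying the free $\cO\otimes\E_n$-algebra on $X$ are,
naturally in $X$,
\[ \Free_{\cO\otimes\E_n}(X)_y\simeq\Sym\bigl(\Sigma^{-n}L_\cO(\Sigma^nX)_y\bigr). \]
\end{cor}
\begin{proof}
By Theorem~\ref{thm:main}(iii) and \eqref{eq:cl}, we have
\[ C_*(\cO\otimes\E_n)(K)\simeq\bigoplus_{\pi\in\Pi_K}\ \bigotimes_{b\in\pi}
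   L_{\cO\otimes\E_n}(b), \]
compatibly with isomorphisms of profiles. Substitute this in the formula for free
algebras over an $\infty$-operad \cite{HA,CH}. The sum over partitions, together
with the nullary operation, gives $\Sym(L_{\cO\otimes\E_n}(X)_y)$. Now apply
Lemma~\ref{lem:shift}.
\end{proof}

We say that an operad is \emph{formal} if its chains are equivalent to its
homology in $\Hopf_C(\cD)$.

\begin{cor}\label{cor:formal}
Let $\cO\in\Op_C$, and suppose there is an integer $a$ such that $L_\cO(K)$ is
concentrated in degree $a(|K|-1)$ for all $K$. Then $\cO\otimes\E_n$ is formal for
every $n\geq2$, and the stabilization homomorphism
\[ \Aut(C_*\cO)\to\Aut(C_*(\cO\otimes\E_2)) \]
factors through a discrete group.
\end{cor}
\begin{proof}
By \eqref{eq:cl} and Lemma~\ref{lem:shift}, the weight $w$ part of
$X=\cl(C_*(\cO\otimes\E_n))$ is concentrated in degree $(a+n)w$. Graded complexes
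with this property form an ordinary symmetric monoidal category, on which homology
is fully faithful. So $X$ is equivalent to its homology, and hence so is
$\tot X\simeq C_*(\cO\otimes\E_n)$. For the same reason $\Aut(\cl(C_*\cO))$ is
discrete, and the stabilization factors through it by Theorem~\ref{thm:main}(ii).
\end{proof}

\begin{example}
Let $\cO$ be any unital operad in sets that has a unital multiplication. By
Lemma~\ref{lem:prim} the hypothesis holds with $a=0$. So $\cO\otimes\E_n$ is formal
for all $n\geq2$, and its homology vanishes in degrees not divisible by $n$, with
\[ H_{nw}\bigl((\cO\otimes\E_n)(K)\bigr)\cong\bigoplus_{\rk\pi=w}\
   \bigotimes_{b\in\pi}\Prim_\cO(b)\otimes\operatorname{sgn}_b^{\otimes n} \]
as vector spaces. This applies to every one-coloured operad in sets with
$\cO(0)=\cO(1)=*$ and $\cO(2)\neq\emptyset$, such as the operad of unital magmas.
For the associative operad it is the formality of $\E_{n+1}$.
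\end{example}

\begin{example}
For $\cO=\E_m$ the hypothesis holds with $a=m-1$. If $m\geq2$, an automorphism of
$\cl(C_*\E_m)$ is determined by its effect on $H_{m-1}\E_m(2)$, so the double
stabilization factors through $\Q^\times$. This is the Hopf operad form of
\cite[Theorem G]{KK}. Theorem~\ref{thm:stable} extends it to all operads and all
maps: what survives double stabilization is exactly the classical limit.
\end{example}

\end{document}
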